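\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Sym}{S}
\DeclareMathOperator{\Alt}{A}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dv}{div}

\begin{document}

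\title[Groups with a large abelian normal subgroup]
{Essential dimension of finite groups with a large abelian normal subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite abelian group and let $\Gamma \subset \Aut(A)$ have order
prime to $|A|$. We show that, once the elementary divisors of $A$ exceed an
explicit bound, the essential dimension of $A \rtimes \Gamma$ over $\bbC$ is the
least rank of a $\Gamma$-lattice mapping onto the character group of $A$. A
similar formula holds over every field of characteristic $0$. In particular,
$\ed(\bbZ/p\bbZ \rtimes \bbZ/\ell\bbZ) = \varphi(\ell)$ for all large primes
$p \equiv 1 \pmod \ell$, although the essential dimension of this group at each
prime is at most $1$. As an application we classify, for every $d$ and up to
finitely many exceptions, the primitive permutation groups of essential
dimension at most $d$.
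\end{abstract}

\maketitle

\section{Introduction}

J.~Buhler and Z.~Reichstein~\cite{BR} defined the essential dimension $\ed(G)$
of a finite group $G$ in order to count the parameters needed in a general
equation with Galois group $G$. It is bounded from below by
\[ \ed^{\rm loc}(G) = \max_p \, \ed(G; p), \]
where $\ed(G;p)$ is the essential dimension at the prime $p$. These local numbers
are given by a theorem of N.~Karpenko and A.~Merkurjev~\cite{KM}. Most known
values of $\ed(G)$ come from an upper bound which happens to meet
$\ed^{\rm loc}(G)$. For example, Reichstein and A.~K.~Shukla~\cite{RS} computed
the essential $2$-dimension of the double covers $\widetilde{\Sym}_n^{\pm}$ and
$\widetilde{\Alt}_n$, and in this way found their essential dimension when $n$ is
a power of $2$. For most $n$ their upper and lower bounds differ.

Finding $\ed(G)$ when $\ed(G) > \ed^{\rm loc}(G)$ is called a problem of Type~II
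in~\cite[Section 5]{R10}. Over $\bbC$, the groups of essential dimension $1$ and
$2$ have been classified in~\cite{BR} and~\cite{D13}, and a few further values,
such as $\ed(\Alt_7) = 4$~\cite{D10}, are known. These results rest on the
classification of varieties of small dimension.

The basic test case is the group $G = \bbZ/p\bbZ \rtimes \bbZ/\ell\bbZ$, where $p$
is a prime and $\bbZ/\ell\bbZ$ acts faithfully. Here $\ed_{\bbC}^{\rm loc}(G) = 1$,
and a construction of A.~Ledet~\cite{L} leads to the upper bound $\varphi(\ell)$.
P.~Brosnan, Reichstein and A.~Vistoli~\cite[Section 4]{BRV} showed that a
conjecture of Ledet in positive characteristic would imply
$\ed_{\bbC}(G) \geqslant n$ when $\ell$ is the $n$th power of a prime.
Reichstein~\cite{R18} used the Jordan property of Cremona groups to prove that
$\ed_{\bbC}(G)$ tends to infinity with $n$. His argument gives no specific value.

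\begin{question} \label{q1}
What is the exact value of $\ed(G)$ for these groups, and for other extensions of
a fixed finite group by a large abelian group? Which groups have essential
dimension at most $d$, when $d \geqslant 3$?
\end{question}

We will answer the first question for coprime faithful extensions. We will answer
the second for primitive permutation groups, up to finitely many exceptions for
each $d$.

Throughout, $k$ is a field of characteristic $0$. For a finite abelian group $A$
we set $A^* = \Hom(A, \overline{k}^{\,*})$. This is a module over $\Aut(A)$ and over
$\Gal(\overline k/k)$. The \emph{elementary divisors} of $A$ are the orders of the
factors in a decomposition of $A$ into cyclic groups of prime power order. If
$\Pi$ is a finite group and $N$ is a finite $\Pi$-module, then $r(\Pi, N)$ will
denote the least rank of a $\Pi$-lattice that maps onto $N$. Finally, set
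\[ q(d) = (5d)^{10 d^3}. \]

\begin{theorem} \label{thm.main1}
Let $A \neq 1$ be a finite abelian group, $\Gamma$ be a subgroup of $\Aut(A)$,
and $G = A \rtimes \Gamma$. Let $\Pi \subset \Aut(A^*)$ be generated by the images
of $\Gamma$ and $\Gal(\overline k/k)$. Assume that $|\Pi|$ is prime to $|A|$, and
set $r = r(\Pi, A^*)$.

\smallskip
{\rm (a)} $\ed_k(G) \leqslant r$.

\smallskip
{\rm (b)} If every elementary divisor of $A$ is greater than $q(r)$, then
\[ \ed_k(G) = r . \]
Moreover, $r$ is then the least dimension of a rationally connected $k$-variety
with a faithful action of $G$.
\end{theorem}

The number $r$ can be read off from the rational representations of $\Pi$;
see~\eqref{e.rank}. In particular, we obtain the following values.

\begin{corollary} \label{cor.main1}
{\rm (a)} Let $p \equiv 1 \pmod \ell$ be a prime and let $\bbZ/\ell\bbZ$ act
faithfully on $\bbZ/p^a\bbZ$. If $p^a > q(\varphi(\ell))$, then
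$\ed_{\bbC}(\bbZ/p^a\bbZ \rtimes \bbZ/\ell\bbZ) = \varphi(\ell)$.

\smallskip
{\rm (b)} Let $\zeta_p$ be a primitive $p$th root of unity and
$\ell = [k(\zeta_p):k]$. If $p > q(\varphi(\ell))$, then
$\ed_k(\bbZ/p\bbZ) = \varphi(\ell)$.

\smallskip
{\rm (c)} Let $A$ be a faithful absolutely irreducible $\bbF_p\Gamma$-module,
where $p \nmid |\Gamma|$. Let $\chi$ be its Brauer character and $m(\chi)$ be the
Schur index of $\chi$ over $\bbQ$. Set
$r = \chi(1) \, [\bbQ(\chi):\bbQ] \, m(\chi)$. If $p > q(r)$, then
\[ \ed_{\bbC}(A \rtimes \Gamma) = r, \quad \text{whereas} \quad
\ed_{\bbC}^{\rm loc}(A \rtimes \Gamma) = \chi(1). \]
\end{corollary}

Thus essential dimension detects character fields and Schur indices of $\Gamma$
which the local invariants miss. As far as we know, these are the first families
of finite groups for which $\ed_{\bbC}$ is known exactly and
$\ed_{\bbC} - \ed_{\bbC}^{\rm loc}$ is unbounded. Some examples are listed in
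Table~\ref{table1}.

\renewcommand{\arraystretch}{1.4}
\begin{table}[ht]
\caption{The groups $G = \bbF_p^{\,n} \rtimes \Gamma$ for large $p$}
\centering
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$\Gamma$ & $\bbZ/\ell\bbZ$ & $Q_8$ & $\widetilde{\Alt}_4$ & $\widetilde{\Alt}_5$
 & $\PSL_2(7)$ & $\widetilde{\Alt}_7$ \\ \hline
$n = \ed_{\bbC}^{\rm loc}(G)$ & 1 & 2 & 2 & 2 & 3 & 4 \\ \hline
$\ed_{\bbC}(G)$ & $\varphi(\ell)$ & 4 & 4 & 8 & 6 & 8 \\ \hline
\end{tabular}
\label{table1}
\end{table}

As an application we will prove the following classification. Recall that an
irreducible equation has a primitive Galois group exactly when the field
generated by one root has no proper intermediate subfields.

\begin{theorem} \label{thm.primitive}
Fix $d \geqslant 1$. For all but finitely many finite primitive permutation groups
$G$, the following conditions are equivalent.

\smallskip
{\rm (i)} $\ed_{\bbC}(G) \leqslant d$.

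{\rm (ii)} $G$ embeds in the Cremona group $\Cr_d(\bbC)$.

{\rm (iii)} $G$ acts faithfully on a rationally connected complex variety of
dimension at most $d$.

{\rm (iv)} $G \simeq A \rtimes \Gamma$, where $\Gamma$ is a finite subgroup of
$\GL_d(\bbZ)$, $p$ is a prime not dividing $|\Gamma|$, and $A$ is a simple
$\Gamma$-submodule of $\bbF_p^{\,d}$ on which $\Gamma$ acts faithfully.
\end{theorem}

The upper bound in Theorem~\ref{thm.main1} is a form of Ledet's construction. Our
contribution is the matching lower bound. It is a consequence of the next theorem.

\begin{theorem} \label{thm.main2}
Let $G$ be a finite group acting faithfully on a rationally connected $k$-variety
of dimension $d \geqslant 1$, and let $A$ be an abelian normal subgroup of $G$.
Let $\Pi \subset \Aut(A^*)$ be generated by the images of $G$ and
$\Gal(\overline k/k)$. Assume that $|\Pi|$ is prime to $|A|$ and that every
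elementary divisor of $A$ is greater than $q(d)$. Then
$r(\Pi, A^*) \leqslant d$.
\end{theorem}

The proof has two parts. We first break the variety up into an equivariant tower
of fibrations whose fibres have explicitly bounded degree. The characters of $A$
occurring on a fibre of dimension $e$ then form a set whose $t$-fold sums number
$O(t^e)$. From this rate of growth we recover a lattice of rank at most $e$.

The first part follows Yu.~Prokhorov and C.~Shramov~\cite{PS} in starting from the
minimal model program. With an unspecified constant it could be deduced from
C.~Birkar's boundedness theorem~\cite{B}. We obtain explicit constants by
combining the differentiation method of L.~Ein, O.~K\"uchle and
R.~Lazarsfeld~\cite{EKL} with chains of curves of small Seshadri quotient, an idea
due to J.-M.~Hwang and J.~Keum~\cite{HK}. Birkar's theorem is used only for
Theorem~\ref{thm.primitive}. The link between large abelian groups acting on Fano
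varieties and tori has been developed by J.~Moraga; see~\cite{M} for a survey. For
explicit restrictions on $p$-groups acting on rationally connected varieties,
see O.~Haution~\cite{H}.

Our results do not determine the essential dimension of $\Sym_n$, $\Alt_n$ or
their double covers, since these groups have no large abelian normal subgroup.
Nor do we list the exceptions in Theorem~\ref{thm.primitive}.

Section~\ref{sect.prelim} collects the known results that we need. The tower is
constructed in Section~\ref{sect.tower}. We prove Theorem~\ref{thm.main2} in
Section~\ref{sect.main2}, Theorem~\ref{thm.main1} and Corollary~\ref{cor.main1} in
Section~\ref{sect.main1}, and Theorem~\ref{thm.primitive} in
Section~\ref{sect.primitive}. Section~\ref{sect.table} accounts for
Table~\ref{table1}.

\section{Preliminaries}
\label{sect.prelim}

Varieties are geometrically integral. We call a $k$-variety \emph{rationally
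connected} if a smooth projective model of it is rationally connected over
$\overline k$. This property holds for unirational varieties and passes to images
of dominant rational maps. An action of a finite group on the function field of a
variety is induced by a regular action on some smooth projective model, so we
pass freely between the two.

\subsection{Essential dimension}

Let $V$ be a faithful representation of a finite group $G$ over $k$. Then
$\ed_k(G)$ is the least dimension of a faithful $G$-variety $X$ which receives a
dominant $G$-equivariant rational map from $V$. Such an $X$ is unirational. Hence
\begin{equation} \label{e.rc}
\text{$G$ acts faithfully on a rationally connected variety of dimension $\ed_k(G)$.}
\end{equation}

\begin{lemma} \label{lem.twist}
Let $X$ be a faithful quasi-projective $G$-variety. Suppose that for every field
$K \supset k$ and every $G$-torsor $\tau$ over $K$, the twisted variety
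${}^\tau\! X$ has a dense set of $K$-points. Then $\ed_k(G) \leqslant \dim X$.
\end{lemma}

\begin{proof}
Let $U \subset X$ be the open set where $G$ acts freely. Take $K = k(V)^G$ and let
$\tau$ be the torsor $k(V)/K$. A $K$-point of ${}^\tau U$ is an equivariant
rational map $V \dasharrow U$. The closure of its image is a faithful
$G$-variety. Compare~\cite[Theorem 1.1]{DR}.
\end{proof}

\begin{lemma} \label{lem.local}
$\ed_{\bbC}(G;p)$ is the least dimension of a faithful complex representation of a
Sylow $p$-subgroup of $G$.
\end{lemma}

\begin{proof} See~\cite[Theorem 4.1]{KM} and~\cite[Lemma 2.2]{RS}.
\end{proof}

\subsection{Lattices}

Let $\Pi$ be a finite group, $p$ be a prime not dividing $|\Pi|$, and $U$ be a
simple $\bbF_p\Pi$-module. For a finitely generated $\Pi$-module $N$, let
$\mu_U(N)$ be the multiplicity of $U$ in $N/pN$.

\begin{lemma} \label{lem.lattice}
Let $N$ be a finite $\Pi$-module of order prime to $|\Pi|$.

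\smallskip
{\rm (a)} A $\Pi$-lattice $M$ maps onto $N$ if and only if
$\mu_U(M) \geqslant \mu_U(N)$ for every prime $p$ dividing $|N|$ and every simple
$\bbF_p\Pi$-module $U$.

\smallskip
{\rm (b)} Suppose $N$ has a filtration with quotients $N_1, \dots, N_s$. For any
positive integers $m_1, \dots, m_s$ we have
$\mu_U(m_1 \cdots m_s N) \leqslant \sum_i \mu_U(m_i N_i)$.
\end{lemma}

\begin{proof}
Since $p \nmid |\Pi|$, the ring $\bbZ_p\Pi$ is a product of matrix algebras over
discrete valuation rings with uniformizer $p$, one for each $U$. Under Morita
equivalence $\mu_U$ becomes the minimal number of generators of a module over such
a ring. Thus $\mu_U$ is subadditive in exact sequences and does not increase on
passing to a submodule or a quotient. Moreover, $M \otimes \bbZ_p$ is projective.

(a) The condition is clearly necessary. If it holds, there is a surjection
$M/pM \to N/pN$ for each $p$ dividing $|N|$. It lifts to a map from $M$ to the
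$p$-primary part of $N$, which is onto by Nakayama's lemma. The sum of these maps
is a surjection $M \to N$.

(b) By induction we may assume that $s = 2$, $N_1 \subset N$ and $N_2 = N/N_1$. Set
$P = m_2 N$. The submodule $m_1(P \cap N_1)$ of $m_1 P$ lies in $m_1N_1$. The
quotient of $m_1 P$ by it is a quotient of $P/(P \cap N_1) \simeq m_2N_2$.
\end{proof}

Each $U$ occurs in the reduction modulo $p$ of exactly one irreducible rational
representation $V$ of $\Pi$, with some multiplicity $\nu_U$;
see~\cite[Section 15.5]{S}. By part (a),
\begin{equation} \label{e.rank}
r(\Pi, N) = \sum_V \dim_{\bbQ}(V) \cdot \max_{p, \, U}
\left\lceil \mu_U(N)/\nu_U \right\rceil .
\end{equation}
The sum is over the irreducible rational representations of $\Pi$. The maximum is
over the primes $p$ dividing $|N|$ and the constituents $U$ of the reduction of $V$
modulo $p$.

\subsection{Fano fibrations}

\begin{lemma} \label{lem.mmp}
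Let a finite group $G$ act on a rationally connected $k$-variety of dimension
$d \geqslant 1$. Then this variety is equivariantly birational to a projective
variety $X$ with terminal singularities, which has an equivariant morphism
$\pi \colon X \to Z$ with connected fibres onto a normal variety $Z$ such that
$\dim Z < d$ and $-K_X$ is $\bbQ$-Cartier and $\pi$-ample.
\end{lemma}

\begin{proof}
Run the equivariant minimal model program over $k$ on a smooth projective model.
Since the variety is uniruled, the program ends with a Mori fibre space;
see~\cite[Corollary 1.3.3]{BCHM} and~\cite{P}.
\end{proof}

Let $Y$ be a complex Fano variety with terminal singularities and $x \in Y$ be a
smooth point. The Seshadri constant of $-K_Y$ at $x$ is
\[ \varepsilon(x) = \inf_C \frac{-K_Y \cdot C}{\mult_x C} > 0, \]
where $C$ runs over the irreducible curves through $x$. On the blow-up $\sigma$ of
$x$, with exceptional divisor $E_x$, the class $-\sigma^*K_Y - cE_x$ is nef and big
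for $0 \leqslant c < \varepsilon(x)$; see~\cite[Section 5.1]{Laz}. The following
lemma is standard.

\begin{lemma} \label{lem.separate}
Let $n = \dim Y$, let $x \neq y$ be smooth points, and let $m \geqslant 0$ be an
integer. If $(m+1)\varepsilon(x) > 2n$ and $(m+1)\varepsilon(y) > 2n$, then the
sections of $-mK_Y$ take arbitrary pairs of values at $x$ and $y$.
\end{lemma}

\begin{proof}
Let $\sigma \colon Y' \to Y$ be the blow-up of both points. The $\bbQ$-Cartier Weil
divisor $D = -(m+1)\sigma^*K_Y - nE_x - nE_y$ is the average of
$-(m+1)\sigma^*K_Y - 2nE_x$ and $-(m+1)\sigma^*K_Y - 2nE_y$. Hence it is nef and
big. The Kawamata--Viehweg theorem~\cite[Theorem 1-2-5]{KMM} gives
$H^1(Y', K_{Y'} + D) = 0$. Since $K_{Y'} + D = -m\sigma^*K_Y - E_x - E_y$, the lemma
follows.
\end{proof}

\section{Towers of fibrations of bounded degree}
\label{sect.tower}

If $W$ is a vector space over a subfield of a field $L$, and $W \subset L$, we write
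$W^t$ for the span of the products of $t$ elements of $W$.

\begin{proposition} \label{prop.tower}
Let a finite group $G$ act on a rationally connected $k$-variety $X$ of dimension
$d$. Then there exist $G$-stable subfields
\[ k = L_0 \subset L_1 \subset \dots \subset L_s = k(X), \qquad
e_i = \trdeg(L_i/L_{i-1}) \geqslant 1, \]
and $G$-stable $L_{i-1}$-subspaces $W_i \subset L_i$ with the following properties.

\smallskip
{\rm (a)} $L_i$ is generated over $L_{i-1}$ by the ratios of elements of $W_i$.

\smallskip
{\rm (b)} $\dim_{L_{i-1}} W_i^t \leqslant (11dt)^{e_i}$ for every $t \geqslant 1$.
\end{proposition}

\begin{proof}
We may assume that $d \geqslant 1$ and that $G$ acts faithfully. Any field between
$k$ and $k(X)$ is the function field of a rationally connected $k$-variety. By
induction on $d$ it therefore suffices to construct the top step, that is,
$L' = L_{s-1}$ and $W' = W_s$. The statement is preserved by extension of the base
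field. So we may assume that $k$ is a finitely generated subfield of $\bbC$. We
choose $X$ and $\pi \colon X \to Z$ as in Lemma~\ref{lem.mmp}.

We will work with generic points. Let $F \subset \bbC$ be a countable field
containing $k$, and let $T \subset X_{\bbC}$ be a variety defined over $F$. A point
$y \in T(\bbC)$ is \emph{$F$-generic in $T$} if $\trdeg(F(y)/F) = \dim T$. The
group $\Aut(\bbC/F)$ acts transitively on these points. A \emph{generic point} will
mean a $k$-generic point of $X$. If $F$ is algebraically closed, the \emph{locus}
of a point over $F$ is the smallest closed subset defined over $F$ which
contains it.

\smallskip
{\bf Step 1: A birational linear system.}
For a generic point $x$, let $Y_x$ be the fibre of $\pi$ through $x$. This is a
terminal Fano variety of dimension $n$, where $1 \leqslant n \leqslant d$, and it is
smooth at $x$. The Seshadri constant $\varepsilon$ of $-K_{Y_x}$ at $x$ does not
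depend on $x$, because all generic points are conjugate.

Let $m \geqslant 0$ be the least integer with $(m+1)\varepsilon > 2n$. By
Lemma~\ref{lem.separate}, sections of $-mK_{Y_x}$ separate any two generic points
lying on $Y_x$. The other points of $Y_x$ lie in a countable union of proper closed
subsets, so $|-mK_{Y_x}|$ defines a birational map. In particular $m \geqslant 1$,
and the minimality of $m$ gives
\begin{equation} \label{e.seshadri}
m\varepsilon \leqslant 2n \leqslant 2d .
\end{equation}

The rational sections of $-mK$ on the generic fibre $X_\eta$ of $\pi$ form a
one-dimensional $k(X)$-vector space with a semilinear $G$-action. By Hilbert's
Theorem 90 it has a non-zero invariant element. Let $H \sim -mK_{X_\eta}$ be the
divisor of this element, and set
\[ W = \{ f \in k(X)^* \mid \dv(f) + H \geqslant 0 \text{ on } X_\eta \} \cup \{0\}. \]
This is a $G$-stable $k(Z)$-subspace of $k(X)$. Its ratios generate $k(X)$ over
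$k(Z)$. No generic point lies in the support of $H$.

\smallskip
{\bf Step 2: A fibration.}
Call an irreducible curve $C \subset Y_x$ through a generic point $x$
\emph{thin at $x$} if
\[ H \cdot C < (2d+1) \mult_x C . \]
Thin curves exist by~\eqref{e.seshadri}. The notion is preserved by $G$ and by
$\Aut(\bbC/k)$. We will construct the quotient of $X$ by chains of thin curves,
along the lines of~\cite[Section IV.4]{K}.

A \emph{chain of length $j$ from $x$} is a sequence
$x = x_0, C_0, x_1, \dots, C_{j-1}, x_j$ with the following properties: $C_i$ is thin
at $x_i$, and $x_{i+1}$ is generic in $C_i$ over the field of definition of
$x_0, C_0, \dots, x_i, C_i$ over $k$. Let $T_i$ be the locus of $x_i$ over
$\overline{k(x)}$. Then $T_{i+1}$ contains $C_i$, hence $x_i$, hence $T_i$. Thus each
$x_i$ specializes to $x$ and is again a generic point. We call $T_j \subset Y_x$ the
\emph{span} of the chain.

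Start with the chain of length $0$. As long as some curve which is thin at the last
point is not contained in the span, use this curve to extend the chain. Each
extension increases the dimension of the span. We end with a span $T$ of some
dimension $e \geqslant 1$ and a chain of length at most $e$. Applying
$\Aut(\bbC/\overline{k(x)})$, we see that
\begin{equation} \label{e.closed}
\text{every curve which is thin at a $\overline{k(x)}$-generic point of $T$ lies in $T$.}
\end{equation}

Let $y$ be $\overline{k(x)}$-generic in $T$. We claim that the span $T'$ of any chain
$y = y_0, C'_0, \dots, y_h$ from $y$ lies in $T$. After applying an automorphism of
$\bbC$ over $\overline{k(y)}$, which does not change $T'$, we may assume that the
field of definition of this chain is algebraically independent of
$\overline{k(x,y)}$ over $\overline{k(y)}$. Suppose $y_i$ is
$\overline{k(x)}$-generic in $T$. Then $C'_i \subset T$ by~\eqref{e.closed}. The
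locus of $y_{i+1}$ over $\overline{k(x)}$ contains $C_i'$, hence $y_i$, so it equals
$T$. By induction $y_h \in T$. Since $T'$ is the locus of $y_h$ over
$\overline{k(x,y)}$, the claim follows.

An automorphism of $\bbC$ over $k$ taking $x$ to $y$ carries our chain to a chain from
$y$ whose span has dimension $e$. By the claim this span is $T$. So $T$ is the
largest span of a chain from $y$. By conjugation, every generic point $z$ has a
largest span $T(z)$, of dimension $e$. In this notation
\[ T = T(x) = T(y). \]

By uniqueness, $T(z)$ is defined over $k(z)$ and $T(gz) = gT(z)$ for $g \in G$. Let
$k_1 \subset k(x)$ be the field of definition of $T$ over $k$. Let $L' \subset k(X)$
correspond to $k_1$ under evaluation at $x$. Then $L'$ does not depend on $x$. It is
$G$-stable, because $T$ and $gT$ have the same field of definition. It contains
$k(Z)$, because $\pi(T) = \{\pi(x)\}$.

The point $y$ is generic in $T(y)$ over the field of definition of $T(y)$. By
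conjugation the same is true of $x$. Thus restriction to $T$ is an isomorphism
$k(X) \simeq k_1(T)$ which takes $L'$ to $k_1$. In particular,
$\trdeg(k(X)/L') = e$. We let $W'$ be the $L'$-span of $W$. It is $G$-stable and
satisfies (a).

\smallskip
{\bf Step 3: The dimension estimate.}
Fix $t \geqslant 1$ and set $\delta = (2d+1)t$. Identify $(W')^t$ with a
$k_1$-subspace $V$ of $k_1(T)$, and set
$V_{\bbC} = V \otimes_{k_1} \bbC \subset \bbC(T)$. Every element of $V_{\bbC}$ is the
restriction of a function $f$ on $Y_x$ with $\dv(f) + tH \geqslant 0$.

A $k_1$-generic point $y$ of $T$ is a generic point of $X$. So $T$ is smooth at $y$
and the elements of $V_{\bbC}$ are regular there. Let $V(y,a) \subset V_{\bbC}$
consist of the functions vanishing at $y$ to order at least $a$.

Let $y$ and $z$ be $k_1$-generic in $T$, and suppose that $z$ lies on a curve
$C \subset T$ which is thin at $y$. We claim that
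\begin{equation} \label{e.ekl}
V(y, \delta + a) \subset V(z, a+1) \quad \text{for every $a \geqslant 0$.}
\end{equation}
This is a form of~\cite[Proposition 2.3]{EKL}. We argue by induction on $a$.

If $f \in V(y,\delta)$ does not vanish on $C$, then intersecting the effective
$\bbQ$-Cartier divisor $\dv(f) + tH$ with $C$ gives
$\delta \mult_y C \leqslant t \, H \cdot C$. This contradicts thinness, and settles
the case $a = 0$.

For the induction step, choose a transcendence basis $u_1, \dots, u_e$ of $k_1(T)$
over $k_1$, with dual derivations $\partial_1, \dots, \partial_e$. The $u_i$ are
\'etale coordinates at each $k_1$-generic point $w$ of $T$. A derivation $D$ of
$\bbC$ over $k_1$ acts on $V_{\bbC}$ through the second factor. For every
multi-index $\alpha$ the chain rule gives
\begin{equation} \label{e.chain}
D\big( (\partial^\alpha f)(w) \big) = (\partial^\alpha Df)(w)
+ \sum_{i=1}^e D(u_i(w)) \cdot (\partial_i \partial^\alpha f)(w).
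\end{equation}
Let $f \in V(y, \delta + a + 1)$. Formula~\eqref{e.chain} at $w = y$ shows that
$Df \in V(y, \delta + a)$ for every $D$. By the induction hypothesis, $f$ and all the
$Df$ lie in $V(z, a+1)$. Formula~\eqref{e.chain} at $w = z$ now gives
\[ \sum_{i=1}^e D(u_i(z)) \cdot (\partial_i\partial^\alpha f)(z) = 0
\quad \text{whenever $|\alpha| = a$.} \]
The numbers $u_i(z)$ are algebraically independent over $k_1$, so the $D(u_i(z))$ can
be prescribed arbitrarily. Hence $f \in V(z, a+2)$, which proves~\eqref{e.ekl}.

Now take the chain $x_0, C_0, \dots, x_j$ of Step 2, with span $T$ and
$1 \leqslant j \leqslant e$. Its curves lie in $T$. Its points are $k_1$-generic in
$T$, because they specialize to $x$ over $\overline{k(x)}$.
Applying~\eqref{e.ekl} $j$ times, we obtain
\[ V(x, e\delta) \subset V(x_j, 1). \]
The left-hand side is spanned by functions defined over $k(x)$. Such a function
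cannot vanish at the $\overline{k(x)}$-generic point $x_j$ of $T$ unless it is zero.
Therefore $V(x, e\delta) = 0$, and
\[ \dim_{L'} (W')^t \leqslant \binom{e\delta + e - 1}{e}
\leqslant \frac{e^e (\delta+1)^e}{e!} \leqslant (11dt)^e . \]
In the last step we used $\delta + 1 \leqslant 4dt$ and
$e^e/e! \leqslant (11/4)^e$.
\end{proof}

\section{Proof of Theorem~\ref{thm.main2}}
\label{sect.main2}

We begin with the lemma which converts polynomial growth into a lattice. For a
subset $S$ of an abelian group, $tS$ denotes the set of sums of $t$ elements of $S$.

\begin{lemma} \label{lem.growth}
Let $1 \leqslant e \leqslant d$ and $b = (5d)^{2d}$. Let $\Pi$ be a finite group, $N$
be a finite $\Pi$-module, and $S \subset N$ be a non-empty $\Pi$-stable subset.
Assume that $S - S$ generates $N$ and that $|tS| \leqslant (11dt)^e$ for all
$t \geqslant 1$. Then there exist a $\Pi$-lattice $M$ of rank at most $e$ and an
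integer $m \geqslant 1$ such that

\smallskip
{\rm (a)} $M$ maps onto the submodule $\{ m x \mid x \in N\}$ of $N$, and

\smallskip
{\rm (b)} every prime power dividing $m$ is at most $b^{5e^2}$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the free abelian group with basis $[x]$, $x \in S - S$. The map
$[x] \mapsto x$ is a surjection of $\Pi$-modules $\Lambda \to N$. By a \emph{short
relation} we mean an element of its kernel of the form
\[ c_0[x_0] + \dots + c_e[x_e], \qquad |c_j| \leqslant b. \]
Let $R \subset \Lambda$ be generated by the short relations. Then $Q = \Lambda/R$ is a
$\Pi$-module which maps onto $N$. We will bound its rank and its torsion.

Let $x_0, \dots, x_e \in S - S$, say $x_j = s_j - s_j'$. Consider the $(b+1)^{e+1}$
sums $\sum c_j x_j$ with $0 \leqslant c_j \leqslant b$. After we add $b\sum s_j'$, they
all lie in $tS$ with $t = (e+1)b$. Since $(11d(e+1))^e \leqslant b$, we have
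$|tS| \leqslant b^{e+1}$. Hence two of the sums are equal. Thus any $e+1$ elements of
$S - S$ satisfy a non-trivial linear relation with coefficients bounded by $b$.

Choose a longest sequence $y_1, \dots, y_h$ in $S - S$ which satisfies no such
relation. Then $h \leqslant e$. Define $\iota \colon \bbZ^h \to \Lambda$ by sending the
$j$th basis vector to $[y_j]$. By maximality, for each $x \in S - S$ there is a short
relation
\[ n_x [x] - \iota(c_x), \]
where $1 \leqslant n_x \leqslant b$ and the entries of $c_x \in \bbZ^h$ are bounded by
$b$. For $x = y_j$ we take $n_x = 1$ and let $c_x$ be the $j$th basis vector.

Let $Q_0 \subset Q$ be the image of $\bbZ^h$. Then $Q_0 \simeq \bbZ^h/P$, where
$P = \iota^{-1}(R)$, and $Q/Q_0$ is killed by
$m_0 = \operatorname{lcm}(1, \dots, b)$. In particular, $Q$ has rank at most $e$.

To bound the torsion of $Q_0$, define $\psi \colon \Lambda \to \bbQ^h$ by
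$\psi([x]) = c_x/n_x$. Then $\psi\iota$ is the identity on $\bbZ^h$. For a short
relation $\rho = \sum c_j[x_j]$, set $n = n_{x_0} \cdots n_{x_e}$ and
$v_\rho = n\psi(\rho)$. This is an integer vector with entries bounded by
$(e+1)b^{e+2}$. Moreover $\iota(v_\rho) \equiv n\rho \equiv 0 \pmod R$, so
$v_\rho \in P$.

On the other hand, $P = \psi\iota(P) \subset \psi(R)$. Hence the vectors $v_\rho$ span
$P \otimes \bbQ$. Choose a basis of $P \otimes \bbQ$ among them. The order $m_1$ of the
torsion subgroup of $\bbZ^h/P$ divides each maximal minor of the matrix formed by this
basis. Thus
\[ m_1 \leqslant e! \, \big( (e+1) b^{e+2} \big)^e \leqslant b^{e^2 + 2e + 1}. \]
(If $P = 0$, then $m_1 = 1$.)

The torsion of $Q$ is killed by $m = m_0m_1$. A prime power dividing $m$ is at most
$bm_1 \leqslant b^{e^2+2e+2} \leqslant b^{5e^2}$. Finally, $m$ times the surjection
$Q \to N$ factors through the lattice $M = Q/Q_{\rm tors}$.
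\end{proof}

We now prove Theorem~\ref{thm.main2}. Take $L_i$, $W_i$ and $e_i$ as in
Proposition~\ref{prop.tower}, and note that $e_1 + \dots + e_s = d$. Let $A_i$ be the
kernel of the action of $A$ on $L_i$. The groups
\[ A = A_0 \supset A_1 \supset \dots \supset A_s = 1 \]
are normal in $G$. Hence the $\Pi$-module $A^*$ has a filtration with quotients
$N_i = (A_{i-1}/A_i)^*$.

Each $\overline L_i = L_i \otimes_k \overline k$ is a field, on which $G$ and
$\Gal(\overline k/k)$ act. The abelian group $A_{i-1}/A_i$ acts
$\overline L_{i-1}$-linearly on $\overline W_i = W_i \otimes_k \overline k$, and this
action is diagonalizable. Let $S_i \subset N_i$ be the set of characters that occur.
We check the hypotheses of Lemma~\ref{lem.growth}.

\begin{itemize}
\item $S_i$ is $\Pi$-stable, because $G$ and $\Gal(\overline k/k)$ permute the
eigenspaces.

\item $S_i - S_i$ generates $N_i$. Indeed, an element of $A_{i-1}$ killed by all these
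differences acts on $\overline W_i$ by a scalar. By
Proposition~\ref{prop.tower}(a) it lies in $A_i$.

\item $|tS_i| \leqslant (11dt)^{e_i}$. Indeed, a product of non-zero eigenvectors in the
field $\overline L_i$ is non-zero, so every character in $tS_i$ occurs in
$\overline W_i^{\,t}$. Now apply Proposition~\ref{prop.tower}(b).
\end{itemize}

We obtain $\Pi$-lattices $M_i$ of rank at most $e_i$, and integers $m_i$, such that $M_i$
maps onto the submodule $m_iN_i$ of multiples of $m_i$. Set
$M = M_1 \oplus \dots \oplus M_s$ and $m = m_1 \cdots m_s$.

Let $p$ be a prime dividing $|A|$. The $p$-part of $m$ is at most
\[ b^{5(e_1^2 + \dots + e_s^2)} \leqslant b^{5d^2} = q(d), \]
so it is smaller than every elementary divisor of $A$. Consequently, multiplication by
$m$ induces an isomorphism $A^*/pA^* \simeq mA^*/pmA^*$. By
Lemma~\ref{lem.lattice}, every simple $\bbF_p\Pi$-module $U$ satisfies
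\[ \mu_U(A^*) = \mu_U(mA^*) \leqslant \sum_i \mu_U(m_iN_i)
\leqslant \sum_i \mu_U(M_i) = \mu_U(M). \]
By Lemma~\ref{lem.lattice}(a), $M$ maps onto $A^*$. Since $M$ has rank at most $d$, the
proof is complete. \qed

\begin{remark}
Some hypothesis on the size of $A$ is needed. The group $\bbF_3^{\,2} \rtimes Q_8$ lies in
the Hessian subgroup of $\PGL_3(\bbC)$, and $\bbZ/11\bbZ \rtimes \bbZ/5\bbZ$ acts
faithfully on the Klein cubic threefold. In both cases $r(\Pi, A^*) = 4$. We have not
tried to optimize $q(d)$.
\end{remark}

\section{Proof of Theorem~\ref{thm.main1}}
\label{sect.main1}

(a) Choose a $\Pi$-lattice $M$ of rank $r$ and a surjection $M \to A^*$. Let $T$ be the
$k$-torus with character lattice $M$, where $\Gal(\overline k/k)$ acts through $\Pi$. The
Galois group acts on $A^*$ by scalars, so its image in $\Pi$ commutes with $\Gamma$. Hence
$\Gamma$ acts on $T$ by group automorphisms defined over $k$. The surjection $M \to A^*$
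embeds the constant group $A$ in $T$, and this embedding is $\Gamma$-equivariant. Thus $G$
acts on the variety $T$ by
\[ (a, \gamma) \cdot x = a \, \gamma(x). \]
This action is faithful, because $\Gamma$ acts faithfully on $A$.

Let $\tau$ be a $G$-torsor over a field $K \supset k$. Let $T'$ and $A'$ be the twists of
the groups $T_K$ and $A$ by the induced $\Gamma$-torsor. Then ${}^\tau T$ is a
$T'$-torsor whose class comes from $H^1(K, A')$. So this class is killed by $|A|$.

The Galois group of $K$ acts on the characters of $T'$ through $\Pi$. Hence $T'$ splits
over an extension of degree dividing $|\Pi|$, and $H^1(K,T')$ is killed by $|\Pi|$. Since
$|A|$ and $|\Pi|$ are coprime, ${}^\tau T \simeq T'$. Tori are unirational, so $K$-points
are dense in ${}^\tau T$. Lemma~\ref{lem.twist} gives $\ed_k(G) \leqslant r$.

\smallskip
(b) Suppose $G$ acts faithfully on a rationally connected $k$-variety of dimension
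$d < r$. Then $d \geqslant 1$ and $q(d) \leqslant q(r)$. Theorem~\ref{thm.main2} gives
$r \leqslant d$, a contradiction. By~\eqref{e.rc}, it follows that
$\ed_k(G) \geqslant r$. The torus $T$ of part (a) is a faithful rationally connected
$G$-variety of dimension $r$. \qed

\begin{proof}[Proof of Corollary~\ref{cor.main1}]
In each case $A$ is a $p$-group and $A^*/pA^*$ is a simple $\Pi$-module.
By~\eqref{e.rank}, $r(\Pi, A^*)$ is the dimension of the irreducible rational
representation whose reduction contains this module.

In (a) and (b), $\Pi$ is cyclic of order $\ell$ and acts on $A^*/pA^*$ by a faithful
character. The rational representation is $\bbQ(\zeta_\ell)$, of dimension
$\varphi(\ell)$. In (c) it is the irreducible rational representation containing
$\overline\chi$, of dimension $\chi(1) \, [\bbQ(\chi):\bbQ] \, m(\chi)$;
see~\cite[Section 12.2]{S}. The values of the essential dimension now follow from
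Theorem~\ref{thm.main1}(b).

It remains to compute the local invariant in (c). We use Lemma~\ref{lem.local}. The Sylow
$p$-subgroup is $A$, which contributes $\dim_{\bbF_p} A = \chi(1)$. Every other Sylow
subgroup embeds in $\Gamma$, and $\chi$ is the character of a faithful complex
representation of $\Gamma$. So the other primes contribute at most $\chi(1)$.
\end{proof}

\begin{remark}
Part (a) of Theorem~\ref{thm.main1} fails without the coprimality assumption. The group
$(\bbZ[\zeta_3]/3) \rtimes \langle \zeta_3 \rangle$ is non-abelian of order $27$. It has
$r = 2$, while its essential dimension over $\bbC$ is $3$ by~\cite{KM}.
\end{remark}

\section{Proof of Theorem~\ref{thm.primitive}}
\label{sect.primitive}

Assume (iv). Dualizing the inclusion $A \subset \bbF_p^{\,d}$ shows that the dual of the
$\Gamma$-lattice $\bbZ^d$ maps onto $A^*$. Theorem~\ref{thm.main1}(a) gives (i). The
construction in its proof, applied to this lattice, gives a faithful action of $G$ on
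$\mathbb G_m^d$. Hence (ii) holds. Clearly (ii) implies (iii), and (i) implies (iii)
by~\eqref{e.rc}.

It remains to show that (iii) implies (iv), with finitely many exceptions. By the theorem
of Prokhorov and Shramov~\cite[Theorem 1.8]{PS}, made unconditional by Birkar~\cite{B},
there is a constant $J = J(d)$ with the following property. Every finite group acting
faithfully on a rationally connected complex variety of dimension at most $d$ has an
abelian normal subgroup $A$ of index at most $J$.

Let $G$ be primitive and satisfy (iii). Discarding finitely many groups, we may assume
that $|G| > J$, so that $A \neq 1$. A non-trivial normal subgroup of a primitive group is
transitive, and a transitive abelian group is regular. Hence $G = A \rtimes \Gamma$, where
$\Gamma$ is the stabilizer of a point and acts faithfully on $A$. By primitivity, $A$ is a
simple $\bbF_p\Gamma$-module for some prime $p$. In particular,
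\[ \dim_{\bbF_p} A \leqslant |\Gamma| \leqslant J . \]
So only finitely many groups $G$ arise for each $p$, and we may assume that
$p > \max(J, q(d))$.

Theorem~\ref{thm.main2} now provides a $\Gamma$-lattice $M$ of rank at most $d$ mapping
onto $A^*$. After adding a trivial summand we may assume that $M$ has rank $d$. The action
of $\Gamma$ on $M$ is faithful, since it is faithful on $A^*$. The dual lattice gives an
embedding $\Gamma \subset \GL_d(\bbZ)$. The dual of the surjection $M/pM \to A^*$ is an
embedding $A \subset \bbF_p^{\,d}$. This proves (iv). \qed

\section{The entries of Table~\ref{table1}}
\label{sect.table}

Every column is an instance of Corollary~\ref{cor.main1}(c). The module
$A = \bbF_p^{\,n}$ is the reduction of a faithful irreducible character $\chi$ of degree
$n$. It is defined over $\bbF_p$ whenever $p \nmid |\Gamma|$ and $p$ splits completely in
$\bbQ(\chi)$. The characters are as follows.

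\begin{itemize}
\item For $\bbZ/\ell\bbZ$, $\chi$ is a faithful linear character. Here
$\bbQ(\chi) = \bbQ(\zeta_\ell)$ and $m(\chi) = 1$.

\item For $Q_8$ and $\widetilde{\Alt}_4$, $\chi$ is the character of degree $2$ given by
the embedding in the rational Hamilton quaternions. Here $\bbQ(\chi) = \bbQ$ and
$m(\chi) = 2$.

\item For $\widetilde{\Alt}_5$, $\chi$ is the character of degree $2$ given by the
embedding in the Hamilton quaternions over $\bbQ(\sqrt5)$. Here
$\bbQ(\chi) = \bbQ(\sqrt 5)$ and $m(\chi) = 2$.

\item For $\PSL_2(7)$ and $\widetilde{\Alt}_7$, $\chi$ has degree $3$ and $4$,
respectively. In both cases $\bbQ(\chi) = \bbQ(\sqrt{-7})$ and $m(\chi) = 1$.
\end{itemize}

\end{document}
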